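\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{quest}[teo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

\title[Fujita's question for pluricanonical direct images]{Fujita's semiampleness question for pluricanonical direct images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fujita asked whether $f_*\omega_{X/Y}$ is semiample for every fibration $f\colon X\to Y$ over a curve. Catanese and Dettweiler showed that it need not be, because its flat summand can have infinite monodromy. We prove that the answer is positive for $f_*\omega_{X/Y}^{\otimes m}$ for every $m\geq 2$, and more generally for klt pairs. Over a base of any dimension, we show that for $m\geq 2$ the flat summand has finite monodromy, of exponent bounded by Betti numbers of cyclic covers of the fibre. No hypothesis is made on minimal models of the fibres.
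\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X\to Y$ be a fibration from a complex projective manifold to a smooth curve. By Fujita's second decomposition theorem \cite{Fu,CD1} we can write
$$f_*\omega_{X/Y}=\mathcal{A}\oplus\mathcal{U},$$
with $\mathcal{A}$ ample and $\mathcal{U}$ hermitian flat. This bundle is semiample exactly when the monodromy of $\mathcal{U}$ is finite. Fujita asked whether that is always so, and Catanese and Dettweiler \cite{CD1,CD2} gave counterexamples.

The decomposition was extended to bases of any dimension by Catanese and Kawamata \cite{CK}. Lombardi and Schnell \cite{LS} then obtained it for the sheaves $f_*\omega_{X/Y}^{\otimes m}$ with $m\geq 2$. Their flat summand is constructed from a singular hermitian metric, and the construction does not control its monodromy. So Fujita's question has a pluricanonical form.

\begin{quest}\label{question}
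Let $m\geq 2$. Is $f_*\omega_{X/Y}^{\otimes m}$ semiample when $Y$ is a curve? For $Y$ of any dimension, does its flat summand have finite monodromy?
\end{quest}

Some cases are accessible by known results. When the fibres have Kodaira dimension zero the sheaf has rank at most one, and one can use Deligne's finiteness theorem as in Kawamata \cite{Ka82}. For klt-trivial fibrations the corresponding statement on the moduli part is due to Ambro \cite{Am}, and it was made effective by Floris \cite{Fl}. When $Y$ is an abelian variety, finiteness follows from generic vanishing theory \cite{LPS}. When the fibres have good minimal models, one can approach the question through Kawamata's theorem on variation \cite{Ka85}.

We answer both parts of Question \ref{question} positively, for all fibrations and with a klt boundary. For a fibration $f\colon (X,\Delta)\to Y$ from a projective klt pair to a smooth projective variety, call an integer $m\geq 1$ \emph{admissible} if $m(K_X+\Delta)$ is Cartier, and set
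$$V_m=f_*\OO_X\big(m(K_{X/Y}+\Delta)\big).$$
A vector bundle is \emph{finite} if it is associated with a representation of the fundamental group with finite image.

\begin{teo}\label{teocurve}
Let $Y$ be a curve. Then either all the non-zero $V_m$ with $m\geq 2$ admissible are ample, or they are all finite. In particular they are all semiample.
\end{teo}

Both hypotheses are needed. Semiampleness fails for $m=1$ by \cite{CD1}, and it fails for log canonical pairs for every $m\geq 2$ (Remark \ref{lc}).

\begin{teo}\label{teogeneral}
Let $Y$ have any dimension and let $m\geq 2$ be admissible. Assume that $V_m$ has a non-zero torsion-free quotient of degree $\leq 0$ with respect to some ample divisor, for instance a non-zero hermitian flat summand. Then $V_m$ is a finite vector bundle.
\end{teo}

The monodromy is controlled by the fibre alone. Set
$$N(b)={\rm lcm}\{k\geq 1\mid \phi(k)\leq b\},$$
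where $\phi$ is Euler's function.

\begin{teo}\label{teoeff}
In the situation of Theorem \ref{teogeneral}, let $b$ be an integer with the following property: for a very general fibre $F$ and every non-zero $s\in H^0(F,m(K_F+\Delta|_F))$, the cover of $F$ obtained by extracting an $m$-th root of $s$ has a smooth projective model, possibly disconnected, with middle Betti number at most $b$. Then the order of every element of the monodromy group of $V_m$ divides $N(b)$.
\end{teo}

Such an integer $b$ exists, because these covers form a bounded family.

Section 2 collects the results on positivity of direct images that we use. In Section 3 we show that, over a curve, the bundles $V_m$ are all ample or all hermitian flat. This step is Viehweg's method, and the alternative goes back to Esnault and Viehweg \cite{EV}.

The main step is in Section 4. We attach to a flat metric on $V_m$ a measure on a projective space, and we show that the monodromy preserves it. We then prove that such a measure has no continuous symmetry, so the monodromy is finite modulo scalars. Images of the measures $|s|^{2/m}$ under ratios of sections also occur in the study of linear isometries of spaces of quadratic differentials \cite{Ma}.

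The scalars are treated in Section 5 with cyclic covers and Deligne's theorem, as in the proof of the finiteness of pluricanonical representations \cite[\S 14]{Ue}. The bound $N(b)$ is obtained as in \cite{Fl}. The three theorems are proved in Section 6.

\section{Notation and known results}

We work over $\C$. A fibration is a surjective morphism with connected fibres, and the boundary of a klt pair is an effective $\Q$-divisor. We write $D=K_{X/Y}+\Delta$.

\begin{oss}\label{smooth}
Let $\mu\colon X'\to X$ be a log resolution. Write $K_{X'}+\Delta'=\mu^*(K_X+\Delta)+E'$, with $\Delta'$ and $E'$ effective and without common components. Then $(X',\Delta')$ is klt and $E'$ is exceptional. For admissible $m$ the divisors $m\Delta'$ and $mE'$ are integral, so the two pairs define the same sheaf $V_m$. From now on we assume that $X$ is smooth and that $\Delta$ has simple normal crossing support.
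\end{oss}

A singular metric on a $\Q$-line bundle is written locally as $e^{-\varphi}$, and $\varphi$ is called its weight. The curvature $dd^c\varphi$ is normalised to represent the first Chern class. An effective $\Q$-divisor $E$ has a canonical plurisubharmonic (psh) weight $\varphi_E$. The function $e^{-\varphi_E}$ is locally integrable exactly when $(X,E)$ is klt.

\begin{defi}
Let $L$ be a line bundle on $X$ with a weight $\psi$, and let $\mathcal{I}(\psi)$ be its multiplier ideal. We set
$$\FF(\psi)=f_*\big(\omega_{X/Y}\otimes L\otimes\mathcal{I}(\psi)\big).$$
Its \emph{$L^2$ metric} is given at almost every $y\in Y$ by $\|t\|^2=\int_{X_y}|t|^2e^{-\psi}$.
\end{defi}

We always take $L=kD-K_{X/Y}=(k-1)D+\Delta$ with $k$ admissible. Then $\FF(\psi)$ is a subsheaf of $V_k$.

\begin{teo}[\cite{PT}, see also {\cite[Theorem 21.1]{HPS}}]\label{positivity}
Let $f\colon X\to Y$ be a projective surjective morphism of complex manifolds and let $\psi$ be psh. Then the $L^2$ metric is a semipositively curved singular hermitian metric on $\FF(\psi)$. The induced metrics on torsion-free quotients of $\FF(\psi)$ and on their determinants are semipositively curved.
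\end{teo}

\begin{teo}[\cite{CP}, see also {\cite[Theorem 26.4]{HPS}}]\label{flatness}
Assume moreover that $Y$ is projective, that $\FF(\psi)\neq 0$ and that $\det\FF(\psi)$ is numerically trivial. Then $\FF(\psi)$ is locally free and its $L^2$ metric is smooth and flat.
\end{teo}

The next statement is the semipositivity of the relative $m$-Bergman kernel metric, together with its extremal property.

\begin{teo}[\cite{BP,PT}]\label{bergman}
Let $m$ be admissible with $V_m\neq 0$. There are a psh weight $\varphi_B$ on $mD$ and a dense Zariski open set $Y_0\subseteq Y$ such that $|s|^2e^{-\varphi_B}$ is locally bounded for every local section $s$ of $V_m|_{Y_0}$.
\end{teo}

\begin{teo}[{\cite[Corollaire 4.2.8]{De}}]\label{deligne}
Let $h\colon W_0\to Y_0$ be a smooth projective morphism over a smooth connected algebraic variety. Every local subsystem of rank one of $R^dh_*\C$ has finite monodromy.
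\end{teo}

\begin{oss}\label{parallel}
On a compact connected complex manifold, a holomorphic section $\sigma$ of a hermitian flat bundle is parallel. Indeed $|\sigma|^2$ is psh, hence constant, and its complex Hessian is $|\nabla\sigma|^2$. Therefore every holomorphic map between hermitian flat bundles is parallel. In particular, the monodromy of such a bundle depends only on its holomorphic structure.
\end{oss}

\section{Reduction to the flat case}

In Sections 3, 4 and 5 the base $Y$ is a curve. Recall from \cite{Ha} that a vector bundle on $Y$ is ample if and only if all its non-zero quotient bundles have positive degree.

\begin{lem}\label{slope}
Let $\theta$ be a smooth real $(1,1)$-form on $Y$ and assume that $dd^c\psi\geq f^*\theta$. Then every quotient bundle $\mathcal{Q}$ of $\FF(\psi)$ satisfies
$$\deg\mathcal{Q}\geq \rk\mathcal{Q}\cdot\int_Y\theta.$$
\end{lem}

\begin{proof}
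On a disc write $\theta=dd^c\tau$. Over this disc the weight $\psi-f^*\tau$ is psh and has the same multiplier ideal as $\psi$. Its $L^2$ metric is that of $\psi$ multiplied by $e^{\tau}$. By Theorem \ref{positivity}, the metric induced by $\psi$ on $\det\mathcal{Q}$ has curvature at least $\rk\mathcal{Q}\cdot\theta$. We conclude by integrating over $Y$.
\end{proof}

\begin{prop}\label{ample}
Assume that some $V_k$ has a subsheaf of positive degree. Then $V_m$ is ample for every admissible $m\geq 2$ with $V_m\neq 0$.
\end{prop}

\begin{proof}
The first step $\mathcal{A}$ of the Harder--Narasimhan filtration of $V_k$ is semistable of positive degree, hence ample. Fix $y\in Y$ and choose $l$ such that $\Sym^l\mathcal{A}\otimes\OO_Y(-y)$ is globally generated. The multiplication map $\Sym^l\mathcal{A}\to V_{kl}$ is not zero, so $klD-f^*y$ is linearly equivalent to an effective divisor. Thus $D\sim_{\Q}E+\varepsilon f^*y$ with $E\geq 0$ and $\varepsilon>0$.

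Let $\theta$ be a positive form of mass one on $Y$. Then $D$ has a weight $\varphi'$ with the same singularities as $\varphi_E$ and with $dd^c\varphi'\geq\varepsilon f^*\theta$. Choose a rational number $0<\delta<1$ such that $(X,\Delta+(m-1)\delta E)$ is klt. On $(m-1)D+\Delta$ consider
$$\psi=\frac{(m-1)(1-\delta)}{m}\,\varphi_B+(m-1)\delta\,\varphi'+\varphi_\Delta .$$
The coefficient of $\varphi_B$ is smaller than one, and $\varphi_B$ is locally bounded above. By Theorem \ref{bergman} and the choice of $\delta$, the sheaves $\FF(\psi)\subseteq V_m$ coincide over $Y_0$.

Since $m\geq 2$, the curvature of $\psi$ dominates a positive multiple of $f^*\theta$. If $\mathcal{Q}$ is a non-zero quotient bundle of $V_m$, the image of $\FF(\psi)$ in $\mathcal{Q}$ has full rank, and it has positive degree by Lemma \ref{slope}. Hence $\deg\mathcal{Q}>0$.
\end{proof}

It remains to study the fibrations that satisfy
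\begin{equation}\label{star}
\text{no $V_k$ with $k$ admissible has a subsheaf of positive degree.}
\end{equation}

\begin{prop}\label{flat}
Assume \eqref{star}, and let $k$ be admissible.
\begin{enumerate}
\item If $\psi$ is a psh weight on $(k-1)D+\Delta$ and $\FF(\psi)\neq 0$, then the $L^2$ metric of $\FF(\psi)$ is smooth and flat.
\item The bundle $V_k$ is hermitian flat.
\end{enumerate}
\end{prop}

\begin{proof}
The degree of $\FF(\psi)$ is non-negative by Lemma \ref{slope} and non-positive by \eqref{star}. So Theorem \ref{flatness} gives (1).

For (2) we may assume $V_k\neq 0$. Take $\psi=\frac{k-1}{k}\varphi_B+\varphi_\Delta$, where $\varphi_B$ is the weight on $kD$ given by Theorem \ref{bergman}. Then $\FF(\psi)\subseteq V_k$ has full rank and degree zero, while $\deg V_k\leq 0$. Hence $\FF(\psi)=V_k$.
\end{proof}

\section{Pluricanonical measures}

\subsection{Absence of continuous symmetries}
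A rational $m$-canonical form $s$ on a projective manifold defines a measure $|s|^{2/m}$.

\begin{lem}\label{rotation}
Let $F$ be a connected projective manifold and let $s$ be a non-zero rational $m$-canonical form with $\int_F|s|^{2/m}<\infty$. Let $u$ be a non-constant rational function on $F$. Then the measure $u_*(|s|^{2/m})$ on $\PP^1$ is not invariant under the group of rotations $t\mapsto e^{i\alpha}t$.
\end{lem}

\begin{proof}
Replacing $F$ by a smooth generically finite cover multiplies the measure by the degree of the cover. So we may assume that $u$ is a morphism and that $s=\eta^m$ for a rational $d$-form $\eta$, where $d=\dim F$. The form $\eta$ is square integrable, hence holomorphic.

Write $t=e^z$. Let $S\subset\C$ be the discrete set of those $z$ for which $e^z$ is a critical value of $u$. For $z\notin S$ let $\vartheta(z)\in H^{d-1}(u^{-1}(e^z),\C)$ be the class of the relative form $\eta/dz$. Then $\vartheta$ is a holomorphic section of a flat bundle on $\C\setminus S$. By Fubini's theorem, the density of our measure in the coordinate $z$ is
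$$\rho(z)=Q\big(\vartheta(z),\vartheta(z)\big).$$
Here $Q$ is a constant multiple of the sesquilinear intersection form, which is flat. In particular $\rho$ is real analytic on the connected open set $\C\setminus S$.

Suppose that the measure is invariant under rotations. Then $(\partial_z-\partial_{\bar z})\rho=0$. Trivialise the flat bundle near a point $z_0\notin S$ and set
$$R(z,w)=Q\big(\vartheta(z),\vartheta(\bar w)\big).$$
This function is holomorphic near $(z_0,\bar z_0)$, and $R(z,\bar z)=\rho(z)$. The holomorphic function $(\partial_z-\partial_w)R$ vanishes on $\{w=\bar z\}$, so it vanishes identically. Therefore
$$R(z,w)=p(z+w)$$
for a holomorphic germ $p$.

The functions $z\mapsto\partial_w^jR(z,\bar z_0)=p^{(j)}(z+\bar z_0)$ are linear combinations of the finitely many coordinates of $\vartheta(z)$. Hence they are linearly dependent. That is, $P(d/dz)\,p=0$ for some non-zero polynomial $P$. In particular $p$ extends to an entire function, and by analytic continuation
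$$\rho(z)=p(2\,{\rm Re}\,z)\qquad\text{on all of }\C\setminus S.$$

The total mass of the measure is finite and positive. So the restriction of $p$ to $\R$ is a non-zero element of $L^1(\R)$. Its Fourier transform $\hat p$ is continuous and satisfies $P(i\xi)\hat p(\xi)=0$. Thus $\hat p=0$, a contradiction.
\end{proof}

Now let $(F,\Delta_F)$ be a klt pair with $F$ a connected projective manifold, and assume that $m\Delta_F$ is integral. Let $E\subseteq H^0(F,m(K_F+\Delta_F))$ be a non-zero subspace with a hermitian inner product. We regard the elements of $E$ as rational $m$-canonical forms. Let $\PP$ be the projective space on which they are the linear forms, and let $\Phi\colon F\dashrightarrow\PP$ be the associated map.

\begin{defi}
Let $s_1,\dots,s_r$ be an orthonormal basis of $E$. The \emph{pluricanonical measure} of $E$ is
$$\nu_E=\Phi_*\Big(\big(|s_1|^2+\dots+|s_r|^2\big)^{1/m}\Big).$$
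\end{defi}

It does not depend on the basis, and it is finite because the pair is klt.

\begin{prop}\label{stabiliser}
The stabiliser of $\nu_E$ in the unitary group $U(E)$ is finite modulo scalars.
\end{prop}

\begin{proof}
The stabiliser is a closed subgroup of $U(E)$ that contains the scalars. If the statement fails, it contains a one-parameter group $\exp(i\alpha A)$ with $A$ hermitian and not scalar. Choose an orthonormal basis $s_1,\dots,s_r$ of eigenvectors of $A$ such that $s_1$ and $s_2$ have different eigenvalues $a_1$ and $a_2$.

The function $\big(|s_1|^2/\sum_j|s_j|^2\big)^{1/m}$ on $\PP$ is invariant under this group. So is its product with $\nu_E$, which is the measure $\Phi_*(|s_1|^{2/m})$. The group multiplies $u=s_2/s_1$ by $e^{i\alpha(a_2-a_1)}$. Hence $u_*(|s_1|^{2/m})$ is invariant under all rotations. But $u$ is not constant on $F$, since $s_1$ and $s_2$ are linearly independent. This contradicts Lemma \ref{rotation}.
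\end{proof}

\subsection{Invariance under monodromy}

\begin{prop}\label{projective}
Assume \eqref{star}, and let $m$ be admissible with $V_m\neq 0$. Then the monodromy group of $V_m$ is finite modulo scalars.
\end{prop}

\begin{proof}
Fix a flat hermitian metric on $V_m$, as Proposition \ref{flat} allows. Let $s_1,\dots,s_r$ be a local parallel orthonormal frame. Two such frames differ by a constant unitary matrix. So $\varphi=\log\sum_j|s_j|^2$ is a globally defined psh weight on $mD$. For $k\geq 1$ consider the psh weight
$$\psi_k=\Big(k-\frac1m\Big)\varphi+\varphi_\Delta$$
on $(km-1)D+\Delta$.

If $P$ is a homogeneous polynomial of degree $k$ in the $s_j$, then
$$|P|^2e^{-\psi_k}\leq C\,e^{\varphi/m}e^{-\varphi_\Delta},$$
which is locally integrable on $X$. Thus multiplication defines a non-zero holomorphic map
$$\Sym^kV_m\longrightarrow\FF(\psi_k)$$
on the whole of $Y$. The $L^2$ metric on the target is flat by Proposition \ref{flat}, and the map is parallel by Remark \ref{parallel}. So the pull-back $q_k$ of the $L^2$ metric is a parallel hermitian form on $\Sym^kV_m$.

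Choose $y\in Y$ such that $F=X_y$ is smooth, $(F,\Delta|_F)$ is klt, the fibre $E$ of $V_m$ at $y$ is $H^0(F,m(K_F+\Delta|_F))$, and the $L^2$ metrics of all the $\FF(\psi_k)$ at $y$ are given by integration over $F$. Almost every point has these properties. For $P,P'\in\Sym^kE$ we get
\begin{equation}\label{moments}
q_k(P,P')=\int_{\PP}\frac{P\,\overline{P'}}{\big(\sum_j|s_j|^2\big)^k}\,d\nu_E .
\end{equation}

The monodromy group $\Gamma\subseteq U(E)$ preserves every $q_k$. As $k$, $P$ and $P'$ vary, the integrands in \eqref{moments} span an algebra of continuous functions on $\PP$. This algebra contains the constants, is stable under conjugation and separates points. By the Stone--Weierstrass theorem it is dense. Hence $\Gamma$ preserves $\nu_E$, and Proposition \ref{stabiliser} applies.
\end{proof}

\section{Bounding the monodromy of a flat line}

\begin{prop}\label{character}
Assume that $V_m$ is hermitian flat, and let $\LL\subseteq V_m$ be a parallel line subbundle with monodromy character $\chi$. Then $\chi$ has finite order. If $b$ is as in Theorem \ref{teoeff}, then $\chi^{N(b)}=1$.
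\end{prop}

\begin{proof}
Let $d$ be the dimension of the fibres. We denote by $s$ a local parallel section of $\LL$ of norm one. It is unique up to a constant of modulus one.

\smallskip
\noindent\underline{Step 1: an auxiliary flat bundle.}
The weight
$$\psi=\frac{m-1}{m}\log|s|^2+\varphi_\Delta$$
on $(m-1)D+\Delta$ is globally defined and psh. The sheaf $\GG=\FF(\psi)\subseteq V_m$ contains $\LL$, because $(X,\Delta)$ is klt. We have $\deg\GG\geq 0$ by Lemma \ref{slope}, and $\deg\GG\leq 0$ because $V_m$ is semistable of degree zero. By Theorem \ref{flatness} the $L^2$ metric of $\GG$ is flat. By Remark \ref{parallel}, $s$ is parallel for its Chern connection.

The ideal $\mathcal{I}(\psi)$ is the multiplier ideal of an effective $\Q$-divisor, so it commutes with restriction to a general fibre $F=X_y$. Regard sections of $mD$ as rational $m$-canonical forms on the fibres. For general $y$, the fibre of $\GG$ at $y$ is then the space of those $t\in H^0(F,m(K_F+\Delta|_F))$ for which
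\begin{equation}\label{norm}
\|t\|^2=\int_F\Big|\frac ts\Big|^2|s|^{2/m}<\infty .
\end{equation}

In fact every rational $m$-canonical form $t$ satisfying \eqref{norm} lies in this space. Along a prime divisor of $F$ with coefficient $\delta\geq 0$ in $\Delta|_F$, we have $\ord s\geq -m\delta$, and \eqref{norm} gives
$$\ord t>\frac{m-1}{m}\ord s-1\geq -m\delta-1 .$$
Since $m\delta$ is an integer, $\ord t\geq -m\delta$.

\smallskip
\noindent\underline{Step 2: the cyclic cover.}
Let $\sigma$ be a non-zero rational section of $\LL$, viewed as a rational relative $m$-canonical form on $X$. Let $W$ be a smooth projective model of an irreducible component of the cover of $X$ defined by an $m$-th root of $\sigma$. We choose $W$ so that the cyclic Galois group $G$ of $W$ over $X$ acts on it. On $W$ there is a rational relative $d$-form $\eta$ with $\eta^m=\sigma$, and $G$ acts on $\eta$ by a character $\kappa$.

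Let $h\colon W\to Y$ be the induced morphism. Let $Y_0\subseteq Y$ be a dense Zariski open set over which $h$ is smooth, $\sigma$ generates $\LL$, and the description in Step 1 holds. Shrinking $Y_0$, we may assume that for $y\in Y_0$ the quotient $W_y/G$ is birational to $X_y$, and that $W_y$ is birational to a union of components of the $m$-th root cover of $X_y$. Let $\mathcal{H}$ be the $\kappa$-eigenbundle of $h_*\omega_{W/Y}$ over $Y_0$.

The rational $d$-forms on $W_y$ with character $\kappa$ are the forms $(t/\sigma)\eta$, where $t$ is a rational $m$-canonical form on $X_y$. Such a form is holomorphic if and only if it is square integrable, that is, if and only if \eqref{norm} holds.

Locally on $Y_0$ write $\sigma=gs$, with $g$ a holomorphic function without zeros. Choose a branch of $g^{1/m}$ and set $\eta_0=g^{-1/m}\eta$, so that $\eta_0^m=s$. By Step 1,
\begin{equation}\label{iso}
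\GG\longrightarrow\mathcal{H},\qquad t\longmapsto\frac ts\,\eta_0,
\end{equation}
is a local holomorphic isomorphism. By \eqref{norm} it is, up to a constant factor, an isometry from the $L^2$ metric to the Hodge metric.

It follows that the Hodge metric of $\mathcal{H}$ is flat. The bundle $\mathcal{H}$ is the smallest piece of the Hodge filtration of the $\kappa$-eigenspace of $R^dh_*\C$. By Griffiths' formula \cite{Gr}, its curvature is the squared norm of its second fundamental form. So $\mathcal{H}$ is preserved by the Gauss--Manin connection, which induces on it the Chern connection. Since \eqref{iso} sends $s$ to $\eta_0$, the section $\eta_0$ is flat for the Gauss--Manin connection.

\smallskip
\noindent\underline{Step 3: conclusion.}
The local sections $\eta_0$ span a local subsystem of rank one of $R^dh_*\C$ on $Y_0$. Its character $\chi_1$ satisfies $\chi_1^m=\chi$ on $\pi_1(Y_0)$, because $\eta_0^m=s$. By Theorem \ref{deligne}, $\chi_1$ has finite order. As $\pi_1(Y_0)\to\pi_1(Y)$ is onto, so does $\chi$.

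Let $y$ be very general, and let $T\subseteq H^d(W_y,\Q)$ be the smallest Hodge substructure whose complexification contains $H^{d,0}(W_y)$. The flat translates of $T$ are again Hodge substructures, with the same Hodge numbers. By minimality, $T$ is therefore invariant under monodromy. Moreover $T$ is a birational invariant of $W_y$, so $\dim T\leq b$.

Each value of $\chi_1$ is thus a root of unity which is an eigenvalue of a rational matrix of size at most $b$. Its order $k$ satisfies $\phi(k)\leq b$. Hence $\chi_1^{N(b)}=1$, and $\chi^{N(b)}=1$.
\end{proof}

\section{Proofs of the main results}

\subsection{Fibrations over a curve}

\begin{proof}[Proof of Theorem \ref{teocurve}, and of Theorem \ref{teoeff} when $\dim Y=1$]
If \eqref{star} fails, all the non-zero $V_m$ with $m\geq 2$ are ample by Proposition \ref{ample}. In this case the hypothesis of Theorem \ref{teoeff} does not hold.

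Assume \eqref{star}, and let $m$ be admissible with $V_m\neq 0$. By Proposition \ref{flat} the bundle $V_m$ is hermitian flat. By Proposition \ref{projective} its monodromy group $\Gamma$ is finite modulo scalars.

Let $\ell$ be any line in the fibre of $V_m$ at the base point. Its stabiliser in $\pi_1(Y)$ has finite index, and so defines a connected finite \'etale cover $Y'\to Y$. The formation of $V_m$ commutes with this base change, and on $Y'$ the line $\ell$ generates a parallel line subbundle. By Proposition \ref{character}, the stabiliser of $\ell$ in $\Gamma$ acts on $\ell$ through a finite group of order dividing $N(b)$.

This stabiliser contains all the scalars of $\Gamma$. So there are finitely many of them, and $\Gamma$ is finite. Taking for $\ell$ the eigenlines of an element $\gamma\in\Gamma$, we find $\gamma^{N(b)}=1$.

Finally, a finite bundle $V$ becomes trivial on a finite \'etale cover. Semiampleness of a line bundle descends along finite surjective morphisms of normal projective varieties, so $\OO_{\PP(V)}(1)$ is semiample.
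\end{proof}

\subsection{Bases of arbitrary dimension}

\begin{proof}[Proof of Theorems \ref{teogeneral} and \ref{teoeff}]
Let $n=\dim Y\geq 2$. Let $H$ be a very ample divisor and $\mathcal{Q}\neq 0$ a torsion-free quotient of $V_m$ with $c_1(\mathcal{Q})\cdot H^{n-1}\leq 0$. Let $C$ be the intersection of $n-1$ very general members of $|H|$, and set $X_C=f^{-1}(C)$.

By Bertini's theorem $X_C$ is smooth and connected, and $(X_C,\Delta|_{X_C})$ is klt. By adjunction $K_{X_C/C}=K_{X/Y}|_{X_C}$. The formation of $V_m$ commutes with restriction to a general hyperplane section, because such a section contains no associated point of $R^1f_*\OO_X(mD)$. So $V_m|_C$ is the $m$-th direct image for the fibration $X_C\to C$.

Both $V_m$ and $\mathcal{Q}$ are locally free along $C$, and $\mathcal{Q}|_C$ has degree $\leq 0$. Thus $V_m|_C$ is not ample. By Theorem \ref{teocurve} it is finite, and in particular $c_1(V_m)\cdot H^{n-1}=0$.

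On $X$ consider $\psi=\frac{m-1}{m}\varphi_B+\varphi_\Delta$. By Theorem \ref{bergman} the subsheaf $\FF(\psi)\subseteq V_m$ has full rank, so its $H$-degree is at most zero. Its determinant is pseudoeffective by Theorem \ref{positivity}, hence numerically trivial. By Theorem \ref{flatness}, $\FF(\psi)$ is a hermitian flat vector bundle.

The two sheaves have the same degree, so the inclusion $\FF(\psi)\subseteq V_m$ is an isomorphism in codimension one. The first is locally free and the second is torsion-free, so they are equal. Hence $V_m$ is hermitian flat.

By the Lefschetz theorem, $\pi_1(C)\to\pi_1(Y)$ is onto. So $V_m$ and $V_m|_C$ have the same monodromy group, which is finite by Remark \ref{parallel}. A very general fibre over $C$ is a very general fibre of $f$. The bound of Theorem \ref{teoeff} therefore follows from the case of curves.
\end{proof}

\begin{oss}\label{lc}
An example of Keel \cite[\S 3]{Ke} shows that Theorem \ref{teocurve} does not extend to log canonical pairs. Let $Y$ be a curve of genus at least two and $X=Y\times Y$. Let $f$ be the second projection and $\Delta$ the diagonal. For $m\geq 2$ we have $R^1f_*\OO_X(mD-\Delta)=0$, so restriction to $\Delta$ gives a surjection $V_m\to\OO_Y$.

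If $V_m$ were semiample, some section of some $\Sym^kV_m$ would have non-zero image in $\OO_Y$. It would give a section of $kmD$ with no zeros on $\Delta$. Then $D$ would be torsion on the first infinitesimal neighbourhood $2\Delta$ of the diagonal.

The kernel of ${\rm Pic}(2\Delta)\to{\rm Pic}(\Delta)$ is $H^1(Y,\omega_Y)\cong\C$, and the exchange of the two factors acts on it by $-1$. Let $K_1$ and $K_2$ be the two pull-backs of $K_Y$, and write
$$2D=(K_X+2\Delta)+(K_1-K_2).$$
The first summand is symmetric, so its class in this kernel is zero. The class of the second is, up to sign, the Atiyah class of $\omega_Y$, which is not zero. Hence $D|_{2\Delta}$ is not torsion, and $V_m$ is not semiample for any $m\geq 2$.
\end{oss}

\end{document}
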